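\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Gf}{\Gamma_{\mathrm f}}
\newcommand{\hm}{\mathrm{hm}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
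\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[On the low-lying eigenvalues of the Pauli operator]{On the low-lying
eigenvalues of the Dirichlet Pauli operator: The prefactor for magnetic fields
of variable sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an asymptotic equivalent of each low-lying eigenvalue of the
semi-classical Dirichlet Pauli operator in a bounded planar domain, for a generic
magnetic field of variable sign. For a single non-degenerate well, the $k$th
eigenvalue behaves like $c_k\,h^{1-k+\theta/2}e^{-2S/h}$. Here $S$ is the maximum of the
solution $w$ of an obstacle problem, and $\theta$ is the harmonic measure of the part of
$\partial\{w>0\}$ where $\nabla w$ vanishes. The factor $c_k$ is an explicit constant if
$\{w>0\}$ is simply connected, and otherwise depends periodically on the fluxes through
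its holes. Multiple and degenerate wells are reduced to an eigenvalue problem in a Hardy
space. In a smooth domain, the regularity that we require of $w$ holds for the field $B+t$, for
every smooth $B$ and almost every real $t$. Without it, the prefactor need not behave like any
power of $h$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Pauli operator}
Let $\Omega\subset\R^2\simeq\C$ be a bounded domain and let $\Ab$ be a bounded vector
potential with magnetic field $B=\curl\Ab$. The Dirichlet Pauli operator is the direct
sum of the Dirichlet realisations of
\[
P_\pm=(-ih\nabla-\Ab)^2\pm hB,\qquad h>0 .
\]
Complex conjugation turns $P_+$ into the operator $P_-$ associated with $-\Ab$. It is
therefore enough to study the eigenvalues $\lambda_1(h)\le\lambda_2(h)\le\dots$ of $P_-$.
We write $C^{p,+}$ for the union of the classes $C^{p,\gamma}$, $\gamma>0$, and make the following standing assumption.

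\begin{assumption}\label{ass}
The boundary $\partial\Omega$ consists of finitely many disjoint Jordan curves. They are
piecewise $C^{2,+}$, with finitely many corners, all of aperture in $(0,\pi)$. The field
$B$ belongs to $C^{0,+}(\overline\Omega)$ and is positive somewhere.
\end{assumption}

Let $\psi_0$ solve $\Delta\psi_0=B$ in $\Omega$, with $\psi_0=0$ on $\partial\Omega$. After a
gauge transformation, $\Ab=(-\partial_2\psi,\partial_1\psi)$, where $\psi-\psi_0$ is a linear
combination of functions $\log|x-q|$ with $q$ in the holes of $\Omega$. The numbers
$\lambda_k(h)$ are then the min-max values of $h\,\cE_h/\cN_h$ on $H^1_0(\Omega)$, where
$\db=\frac12(\partial_1+i\partial_2)$ and
\begin{equation}\label{forms}
\cE_h(v)=4h\int_\Omega|\db v|^2e^{-2\psi/h}\,dx,\qquad
\cN_h(v)=\int_\Omega|v|^2e^{-2\psi/h}\,dx .
\end{equation}

\subsection{The state of the art}
For $B>0$, Helffer and Sundqvist \cite{HS1,HS2}, following Ekholm, Kova\v r\'ik and
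Portmann \cite{EKP}, proved that $h\log\lambda_1(h)\to2\inf\psi_0$. Suppose in addition that
$\Omega$ is smooth and simply connected and that $\psi_0$ has a unique, non-degenerate minimum.
Barbaroux, Le~Treust, Raymond and Stockmeyer \cite{BLRS} then showed that $\lambda_k(h)$
is of the exact order $h^{1-k}e^{2\inf\psi_0/h}$, with bounds expressed through Hardy and
Segal--Bargmann norms. Positive radial fields on an annulus are treated in \cite{LB}.

For fields of variable sign in simply connected domains with $\inf\psi_0<0$, the main theorem of
Helffer, Kova\v r\'ik and Sundqvist \cite[Theorem~2.1]{HKS} and the lower bound of \cite{EKP} give
\begin{equation}\label{HKS}
-2\Osc\psi_0\le\liminf_{h\to0}h\log\lambda_1(h)\le\limsup_{h\to0}h\log\lambda_1(h)\le2\inf\psi_0 .
\end{equation}
It is suggested in \cite{HKS} that the best upper bound should come from a free boundary problem.

Related questions have since been studied for the $\db$ operator. Sj\"ostrand and Vogel \cite{SV}
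computed its exponentially small singular values in two models with separated variables.
Hitrik, Sj\"ostrand and Vogel \cite{HSV} counted them on closed surfaces, using superharmonic
Carleman weights optimised through a double obstacle problem. Our estimate \eqref{apriori} is
of that type. Hedenmalm and Wennman \cite{HW} expanded weighted Bergman kernels at a point
enclosed by a real-analytic Jordan free boundary. Their problem is dual to ours, and the Gaussian
layer and the weight $\sqrt{|B|}$ that we meet below already occur there.

We know of no result on the prefactor of $\lambda_k(h)$ for fields of variable sign, apart
from separable models. The main new feature is that the fixed and the free boundary contribute
with different powers of $h$.

\section{Main results}

\subsection{The obstacle problem}
Let $w$ minimise $\int_\Omega(\frac12|\nabla w|^2-Bw)\,dx$ among the non-negative
functions in $H_0^1(\Omega)$. Put
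\[
\omega=\{w>0\},\qquad S=\max w,\qquad \Psi=\psi+w .
\]
It is classical \cite{Fr,Gr} that $w\in C^1(\overline\Omega)$, that
$-\Delta w=B\mathbf 1_\omega\ge B$, and that $\omega\supset\{B>0\}\cap\Omega$. The function
$\Psi$ is the least superharmonic majorant of $\psi$, and it is harmonic in $\omega$.
The minimum principle for $w+\psi_0$ gives $S\ge-\inf\psi_0$, with strict inequality as soon as
$\psi_0$ takes a positive value. We write $d(x)=\dist(x,\R^2\setminus\omega)$.

\begin{definition}
The field $B$ is \emph{regular} if $\omega$ is locally the epigraph of a Lipschitz function
near each point of $\partial\omega$, and if
\begin{equation}\label{reg}
w\ge c\,\delta^Nd^2\quad\text{in }\omega,\qquad\text{where }\delta=\min\{1,\dist(\cdot,Z)\},
\end{equation}
for some $c,N>0$ and some finite set $Z\subset\partial\Omega$ containing the corners.
\end{definition}

Let $B$ be regular, and put $a=|\nabla w|$ on $\partial\omega$. We split $\partial\omega$ into three parts and define
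\[
\kappa=\begin{cases}
2&\text{on }\Gamma_+=\{a>0\}\subset\partial\Omega,\\
2\sqrt{|B|/\pi}&\text{on }\Gamma_0=\{a=0\}\cap\partial\Omega,\\
\sqrt{|B|/\pi}&\text{on the free boundary }\Gf=\partial\omega\cap\Omega .
\end{cases}
\]
With $\hm_x$ the harmonic measure of $\omega$ at $x$, let
\[
a_h=a+\sqrt h,\qquad U_h(x)=\int_{\partial\omega}\log a_h\;d\hm_x .
\]

The set $\omega$ may have holes even if $\Omega$ has none. For each component of $\omega$,
choose a point $p_j\notin\overline\omega$ in each of its holes, and put
$m_\alpha(z)=\prod_j|z-p_j|^{2\alpha_j}$ on the closure of that component. There is a unique family
$\alpha(h)$ of numbers in $[0,1)$ such that
\begin{equation}\label{G}
2\Psi/h-U_h+\log m_{\alpha(h)}=\log|G_h|^2
\end{equation}
for a holomorphic function $G_h$ in $\omega$. Indeed, $2\pi\alpha_j(h)$ must equal, modulo $2\pi$,
the flux of $\nabla(U_h/2-\Psi/h)$ out of the $j$th hole.

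\subsection{The eigenvalues of $P_-$}
For $z_0\in\omega$, let
\[
C_k(\alpha)=\inf\int_{\partial\omega}\kappa\,\frac{m_\alpha}{m_\alpha(z_0)}\,|f|^2\,ds,
\]
where the infimum is over $f\in H^\infty(\omega)$ with $f=(z-z_0)^{k-1}+O((z-z_0)^k)$ at $z_0$.
This is an extremal constant of the kind studied by Widom \cite{Wi}. It is positive, continuous
and $1$-periodic in each $\alpha_j$. Our main result is the following.

\begin{theorem}\label{main}
Let $B$ be regular. Assume that $w$ attains its maximum at a single point $z_0$, and that
$H=\det\Hess w(z_0)>0$. Then, for each $k\ge1$, as $h\to0$,
\[
\lambda_k(h)\sim\frac{\sqrt H}{\pi\,(k-1)!}\Bigl(\frac{2H}{B(z_0)}\Bigr)^{k-1}
C_k(\alpha(h))\;h^{1-k}\,e^{U_h(z_0)}\,e^{-2S/h}.
\]
In particular,
\[
\lambda_k(h)=h^{1-k+\theta/2+o(1)}e^{-2S/h},\qquad \theta=\hm_{z_0}(\Gf\cup\Gamma_0).
\]
\end{theorem}

\begin{corollary}\label{cor}
Assume in addition the Szeg\H o condition
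\begin{equation}\label{Sz}
A:=\int_{\Gamma_+}\log a\;d\hm_{z_0}>-\infty .
\end{equation}
Then $e^{U_h(z_0)}\sim e^Ah^{\theta/2}$. If, moreover, the component of $\omega$ containing $z_0$ is
simply connected, with conformal radius $\varrho$ at $z_0$, then
\[
\lambda_k(h)\sim\frac{2\varrho\sqrt H}{(k-1)!}\Bigl(\frac{2\varrho^2H}{B(z_0)}\Bigr)^{k-1}
\exp\Bigl(A+\int_{\partial\omega}\log\kappa\;d\hm_{z_0}\Bigr)\,h^{1-k+\theta/2}\,e^{-2S/h}.
\]
\end{corollary}

For a positive field in a simply connected domain without corners, we have $w=-\psi_0$ and
$\theta=0$, and the constant is the one conjectured in \cite{BLRS}. For the affine
fields left open in \cite[Section~6]{HKS}, we show in Section~\ref{s-ex} that
Corollary~\ref{cor} applies with $0<\theta<1$.

The next theorem makes no assumption on the maxima of $w$. Let $L=\{w\ge S/2\}$.

\begin{theorem}\label{general}
If $B$ is regular, then $\lambda_k(h)\sim\mu_k(h)$ for each $k\geq1$, where
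\[
\mu_k(h)=\inf_{\substack{V\subset H^\infty(\omega)\\ \dim V=k}}\ \max_{v\in V\setminus\{0\}}\
\frac{h\int_{\partial\omega}\kappa\,(a+\sqrt h)\,|v|^2e^{-2\psi/h}\,ds}{\int_L|v|^2e^{-2\psi/h}\,dx}.
\]
\end{theorem}

\subsection{The regularity hypothesis}
Almost every smooth field is regular, in the following sense.

\begin{theorem}\label{generic}
Let $\partial\Omega$ be smooth and $B\in C^\infty(\overline\Omega)$. For almost every $t>-\max B$, the field $B+t$ is
regular and satisfies \eqref{Sz} for every $z_0\in\omega$. The fields that satisfy \eqref{Sz} and
all the hypotheses of Theorem~\ref{main} are $C^\infty$-dense among the smooth fields that are positive somewhere.
\end{theorem}

It follows that $h\log\lambda_k(h)\to-2S$ under Assumption~\ref{ass} alone
(Remark~\ref{rate}). One could hope that the prefactor, too, always has an exponent. This is false.

\begin{theorem}\label{counter}
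Let $\Omega$ be the unit disc and let $m\ge1$ be an integer. There is a field $B\in C^m(\overline\Omega)$ with the
following properties. It vanishes only on interior circles, and to first order. The function $w$ has a
unique, non-degenerate maximum. The quotient $\log\bigl(\lambda_1(h)e^{2S/h}\bigr)/\log h$ has no limit as $h\to0$.
\end{theorem}

\section{Proof of Theorems~\ref{main} and~\ref{general}}

In this section $B$ is regular. We shall write $v=G_hf$ and show that $\cE_h(v)$ converges, in the
variational sense, to a Hardy norm of $f$.

The notation $X\lesssim Y$ means $X\le C\delta(x)^{-N}Y$, where $x$ is the current point and $C,N$ depend
only on the data and may grow from line to line. Only finitely many exponents $N$ occur. We fix an
integer $M$ larger than all of them and put $\Pi(z)=\prod_{p\in Z}(z-p)^M$. All our test functions
contain the factor $\Pi$, which absorbs these losses. The inner unit normal of $\omega$ is denoted by $n$.

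\subsection{A priori estimates}
A smooth piece of $\partial\Omega$ can be flattened by a conformal map $\Phi$ of class $C^{2,+}$.
Hence $w$ locally solves
\begin{equation}\label{local}
w\ge0,\qquad \Delta w=b\,\mathbf 1_{\{w>0\}}\le b,\qquad b=-|\Phi'|^2\,B\circ\Phi,
\end{equation}
either in a disc (with $\Phi$ the identity), or in an upper half-disc with $w=0$ on the diameter. The first lemma is standard
and does not use the regularity of $B$.

\begin{lemma}\label{l-growth}
If $w$ and $\nabla w$ vanish at $y$ in \eqref{local}, then
\begin{equation}\label{growth}
\sup_{D(y,r/2)}w\le Cr^2\sup_{D(y,r)}|b| .
\end{equation}
Moreover, $|\nabla w(x)-\nabla w(x')|\lesssim|x-x'|$ for all $x,x'\in\overline\Omega$.
\end{lemma}

\begin{proof}
Put $\rho(x)=r$ in the case of the disc, and $\rho(x)=\min(r,x_2)$ in that of the half-disc. Let $w_1\ge0$ be the
harmonic replacement of $w$ in the part of $D(y,r)$ that lies in the domain. Then $|w-w_1|\le Cr\rho\sup|b|$.
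By the interior and boundary Harnack inequalities, $w_1/\rho$ is comparable to a constant in
$D(y,r/2)$. Since $w/\rho$ vanishes at $y$, we obtain \eqref{growth}.

Let $K=\{w=|\nabla w|=0\}$. Schauder estimates on $D(x,\frac12\dist(x,K))$, together with
\eqref{growth}, bound $\Hess w$ locally off $K$, while $\Hess w=0$ almost everywhere on $K$. Applying this after
rescaling $D(x,c\delta(x))$ to unit size gives $|\Hess w|\le C\delta^{-2}$. This proves the last claim for
$|x-x'|\le c\delta(x)$. Otherwise it follows from the boundedness of $\nabla w$.
\end{proof}

\begin{lemma}\label{l-taylor}
For almost every $y\in\Gf\cup\Gamma_0$ we have $-B(y)\ge c\delta(y)^N$ and
\[
\nabla w(x)=|B(y)|\,\bigl(n\cdot(x-y)\bigr)\,n+o(|x-y|)\qquad\text{as }x\to y\text{ in }\overline\omega .
\]
The inequality holds at every point of $\Gf$.
\end{lemma}

\begin{proof}
Away from $Z$, the matrix $\Hess w=\Hess\Psi-\Hess\psi$ is the sum of a bounded harmonic matrix and a
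continuous one. By Fatou's theorem it has a non-tangential limit $Q$ at almost every $y$, with trace $-B(y)$.
Thus $\nabla w(x)=Q(x-y)+o(|x-y|)$ in non-tangential cones. If $\partial\omega$ has a tangent at $y$, this
extends to $\overline\omega$ because $\nabla w$ is Lipschitz near $y$. If $y$ is also a density point of $\{a=0\}$,
then $Q$ annihilates the tangent, so that $Q=-B(y)\,n\otimes n$. Now \eqref{reg} along the normal gives the
inequality, which extends to all of $\Gf$ by continuity.
\end{proof}

Put $r_h(x)=\min\{\sqrt h,\dist(x,\partial\Omega)\}$.

\begin{lemma}
For $v\in H_0^1(\Omega)$, the function $u=|v|e^{-\Psi/h}$ satisfies
\begin{gather}
h\int_\Omega|\nabla u|^2+\int_{\Omega\setminus\omega}|B|\,u^2\le\cE_h(v),\label{apriori}\\
h\int_{\{0<d\le\sqrt h\}}\delta^N\,\frac{u^2}{r_h^2}\le C\,\cE_h(v).\label{hardy}
\end{gather}
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\Psi\ge\psi$ decreases $h\cE_h(v)$. The result is the quadratic form of $P_-$ for the
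field $\Delta\Psi=-|B|\mathbf 1_{\Omega\setminus\omega}$, evaluated at $ve^{-\Psi/h}$. The diamagnetic
inequality then gives \eqref{apriori}. In particular $h\int_\Omega u^2\le C\cE_h(v)$.

By Hardy's inequality in $\Omega$, it remains to bound the integral of $\delta^Nu^2$ over $\{0<d\le\sqrt h\}$.
Extend $u$ by zero, and cover this set, with bounded overlap, by discs $D=D(y,2\sqrt h)$ with $y\in\partial\omega$.
If $\dist(y,\partial\Omega)\le\sqrt h$, then $u$ vanishes on a fixed fraction of $D$, and so
$\int_Du^2\le Ch\int_D|\nabla u|^2$. Otherwise $y\in\Gf$ and $\delta^N\le C|B(y)|$ on $D$, and there are two cases.
If $|B|\ge|B(y)|/2$ on $D(y,\sqrt h)$, we use \eqref{apriori} and the Poincar\'e inequality
\[
\int_Du^2\le Ch\int_D|\nabla u|^2+C\int_{D(y,\sqrt h)\setminus\omega}u^2 .
\]
If not, H\"older continuity gives $|B(y)|\le Ch^{\gamma}$ for a fixed $\gamma>0$. Then $\delta^N\le Ch$ on $D$ for a
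larger $N$, and these discs contribute at most $Ch\int_\Omega u^2$ in total.
\end{proof}

\subsection{The boundary layer}
Cover $\partial\omega$ by finitely many charts, in each of which $\omega$ is a Lipschitz epigraph in a direction $e$.
Integrals near $\partial\omega$ are computed with a partition of unity and the coordinates
\begin{equation}\label{coord}
x=y+te,\qquad t=\frac{hT}{a_h(y)\;e\cdot n(y)},\qquad dx=\frac{h}{a_h(y)}\,dT\,ds(y),
\end{equation}
where $y\in\partial\omega$ and $T>0$. Here $t$ is comparable to $d(x)$, and $t\le C\sqrt h\,T$. Put
$\sigma=\sqrt{2w}$ in $\omega$, and
\[
s_y(T)=\sqrt{2T}\quad(y\in\Gamma_+),\qquad s_y(T)=\sqrt{|B(y)|}\;T\quad(y\in\Gf\cup\Gamma_0).
\]
Let $J_y=\R$ for $y\in\Gf$, and $J_y=(0,\infty)$ otherwise. The weight $\kappa$ was chosen so that
\begin{equation}\label{kappa}
\frac1{\kappa(y)}=\int_{J_y}e^{-s_y(T)^2}\,dT .
\end{equation}

\begin{lemma}\label{l-layer}
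In the coordinates \eqref{coord},
\begin{equation}\label{dom}
\frac{e^{U_h(x)}}{a_h(y)}+\frac{a_h(y)}{e^{U_h(x)}}+\frac{|\nabla w(x)|}{a_h(y)}\lesssim1+T\lesssim1+\frac{w(x)}h .
\end{equation}
For almost every $y$ and every fixed $T>0$, as $h\to0$,
\begin{equation}\label{lim}
\frac{e^{U_h(x)}}{a_h(y)}\to1,\qquad\frac{\sigma(x)}{\sqrt h}\to s_y(T),\qquad
\frac{|\nabla w(x)|}{a_h(y)}\to s_y(T)s_y'(T).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\nabla w$ and the last two limits follow from Lemmas~\ref{l-growth} and~\ref{l-taylor}.

For $y'\in\partial\omega$, put $\rho=|y'-x|/t$. Lemma~\ref{l-growth} gives $|a(y')-a(y)|\lesssim t(1+\rho)$. Hence
\begin{equation}\label{logs}
\Bigl|\log\frac{a_h(y')}{a_h(y)}\Bigr|\le\log\Bigl(1+\frac{|a(y')-a(y)|}{\sqrt h}\Bigr)
\le\log\bigl(1+C\delta(x)^{-N}T\bigr)+\log(1+\rho).
\end{equation}
Beurling's estimate \cite{GM} gives $\hm_x(\{\rho>\rho_0\})\le C\rho_0^{-1/2}$. Integrating \eqref{logs} against
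$\hm_x$ proves the bounds on $U_h$. For the first limit it now suffices that
$|a(y')-a(y)|=o(\sqrt h)$ when $\rho$ stays bounded. On $\Gamma_+$ this holds because $t=O(h)$. At almost every other
$y$ it holds because $t=O(\sqrt h)$ and, by Lemma~\ref{l-taylor}, $a(y')=o(|y'-y|)$.

Finally, $w\ge0$ on $D(x,d(x))$, so Taylor's formula and \eqref{reg} give
$d\,|\nabla w|\lesssim w+d^2\lesssim w$ at $x$. Therefore $t\,(a(y)+t)\lesssim w(x)$. The left-hand side is at
least $ch\min(T,T^2)$, which completes the proof of \eqref{dom}.
\end{proof}

\subsection{The limiting space}
It suffices to argue along sequences $h\to0$ for which $\alpha(h)$ converges to some $\alpha$. We fix such a sequence.

Let $E^2(\omega)$ be the Hardy--Smirnov space. We use two classical facts, valid for Lipschitz boundaries
\cite[Chapter~10]{Du}. First, the rational functions with poles off $\overline\omega$ are dense in $E^2(\omega)$.
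Second, if the Cauchy integral of $\varphi\in L^2(\partial\omega)$ vanishes off $\overline\omega$, then in $\omega$
it is an element of $E^2(\omega)$ with boundary values $\varphi$. Define
\[
\|f\|_\alpha^2=\int_{\partial\omega}\kappa\,m_\alpha|f|^2\,ds,\qquad
\cH=\{f:\ \Pi f\in E^2(\omega),\ \|f\|_\alpha<\infty\}.
\]
By Lemma~\ref{l-taylor}, $|\Pi|^2\le C\kappa$. Hence $\cH$ is a Hilbert space, and its unit ball is compact for
locally uniform convergence.

Let $\cR\subset H^\infty(\omega)$ consist of the functions $\Pi r$, where $r$ is rational with poles off $\overline\omega$.
This space is dense in $\cH$. To see this, put $\Pi_j=\Pi/\prod_{p\in Z}(z-p^{(j)})^M$, where $p^{(j)}\to p$
non-tangentially from outside $\Omega$. The $\Pi_j$ are uniformly bounded on $\overline\Omega$ and tend to $1$ off $Z$.
So $\Pi_j^2f\to f$ for $f\in\cH$, and it remains to approximate $\Pi_jf\in E^2(\omega)$ by rational functions.

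By \eqref{G},
\begin{equation}\label{weight}
|G_h|^2e^{-2\psi/h}=m_{\alpha(h)}\,e^{\sigma^2/h-U_h}\quad\text{in }\omega .
\end{equation}
We need to extend $G_h$ slightly across $\Gf$. At each point of $\Gf$, the field is negative and $\{w=0\}$ has
positive density. At such a point, for a H\"older continuous field, the free boundary is locally a $C^{1,+}$ curve and
$w|_\omega$ is $C^2$ up to it; see \cite{Ca1} and \cite[Theorem~1.1]{FGS}.

In a small box around the point, write $\Psi=\re F$ and $G_h=\exp(F/h+F_h)$, with $F$ and $F_h$ holomorphic on the side of
$\omega$. Then $F$ is $C^2$ up to $\Gf$. Since $U_h$ is constant on $\Gf$ and $|U_h|\le C|\log h|$, the boundary
gradient estimate gives $|\nabla F_h|\le C|\log h|$ in a smaller box. Extend $F$ to that box as a $C^2$ function,
and $F_h$ as a Lipschitz function with the same bound. Then $\db F=o(\dist(\cdot,\Gf))$. The $C^2$ function
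$\re F-\psi$ vanishes to second order on $\Gf$, with Hessian $|B|\,n\otimes n$. Near $\Gf$ it therefore equals $\sigma^2/2$,
for a $C^1$ extension of $\sigma$ which is negative outside $\overline\omega$ and satisfies
$|\nabla\sigma|^2=|B|$ on $\Gf$. For fixed $R$ we obtain, uniformly on $\{|\sigma|\le R\sqrt h\}$,
\begin{equation}\label{ext}
|G_h|^2e^{-2\psi/h}=\bigl(m_\alpha+o(1)\bigr)h^{-1/2}e^{\sigma^2/h},\qquad \db G_h=o(h^{-1/2})\,G_h .
\end{equation}

We call a smooth function $0\le\eta\le1$ \emph{admissible} if it is compactly supported in finitely many disjoint boxes of
this kind. The length of $\Gf\setminus\{\eta=1\}$ can be made arbitrarily small. By the \emph{outer strip} we mean
$\supp\eta\cap\{-R\sqrt h\le\sigma\le0\}$. There we put $\sigma=\sqrt h\,s_y(T)$ with $T\le0$, so that
$dx=(1+o(1))\sqrt h\,dT\,ds$.

\subsection{The upper bound}

\begin{proposition}\label{p-up}
Let $V\subset\cR$ be a finite-dimensional subspace, and let $\eps>0$. For small $h$ there is a linear map
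$f\mapsto v_h$ from $V$ to $H^1_0(\Omega)$ such that $v_h=G_hf$ on $L$ and $\cE_h(v_h)\le(1+\eps)\|f\|^2_\alpha$.
\end{proposition}

\begin{proof}
For a profile $p$, put
\[
\kappa_p(y)=\int_{J_y}e^{s_y(T)^2}\bigl|\partial_T\,p(s_y(T))\bigr|^2\,dT .
\]
By \eqref{kappa}, the profiles $1-e^{-s^2}$, $\erf s$ and $\frac12(1+\erf s)$ give $\kappa_p=\kappa$ on $\Gamma_+$,
$\Gamma_0$ and $\Gf$, respectively. Truncating their derivatives and normalising, we find smooth profiles $p_+,p_0,p_{\mathrm f}$ with
$\kappa_{p_j}\le(1+\eps/3)\kappa$ on $\Gamma_j$. They equal $1$ on $[R,\infty)$, the first two vanish near
$(-\infty,0]$, and the third vanishes on $(-\infty,-R]$.

Take a smooth partition of unity $\eta_++\eta_0+\eta_{\mathrm f}=1$, with $\eta_{\mathrm f}$ admissible, such that $\eta_j=1$ on
$\Gamma_j$ outside an exceptional set of small length. Put
\[
v_h=\chi_hG_hf,\qquad\chi_h=\sum_j\eta_j\,p_j(\sigma/\sqrt h),
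\]
in $\omega$ and in the outer strip, and $v_h=0$ elsewhere. This is a Lipschitz function with compact support in $\Omega$.
Since $\chi_h$ is real, \eqref{weight} shows that the contribution of $\omega$ to $\cE_h(v_h)$ is
\[
\iint m_{\alpha(h)}|f|^2\,e^{\sigma^2/h}\,\frac{a_h}{e^{U_h}}\,\Bigl|\frac h{a_h}\nabla\chi_h\Bigr|^2\,dT\,ds .
\]
The integrand vanishes unless $\sigma\le R\sqrt h$. With $s=\sigma/\sqrt h$, we have
\[
\frac h{a_h}\nabla\bigl(p_j(s)\bigr)=\frac{p_j'(s)}{s}\,\frac{\nabla w}{a_h}=p_j'(s)\,\frac{\sqrt h}{a_h}\,\nabla\sigma .
\]
We use the first expression for $p_+$ and $p_0$, and the second for $p_{\mathrm f}$. The terms with $\nabla\eta_j$ are $O(\sqrt h)$.
By \eqref{dom} and $|f|\le C\delta^M$, the integrand is at most $C(1+T)^{-2}$.

Dominated convergence, with \eqref{lim} in $\omega$ and \eqref{ext} in the outer strip, now gives
\[
\cE_h(v_h)\to\int_{\partial\omega}\kappa_{p^y}(y)\,m_\alpha|f|^2\,ds,\qquad p^y=\sum_j\eta_j(y)p_j .
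\]
The weight $\kappa_{p^y}(y)$ is bounded independently of the partition. It is at most $(1+\eps/3)\kappa$ off the exceptional
set. As $V$ is finite-dimensional, the claim follows once this set is short enough.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{p-low}
Let $v_h\in H_0^1(\Omega)$ satisfy $\cE_h(v_h)\le1$, and put $f_h=v_h/G_h$ in $\omega$. On each open set $\omega'\Subset\omega$, the function $f_h$
differs from a holomorphic function by $O(e^{-c/h})$ in $L^2$. A subsequence of $(f_h)$ converges in
$L^2_{\mathrm{loc}}(\omega)$ to some $f\in\cH$ with $\|f\|_\alpha\le1$.
\end{proposition}

\begin{proof}
Let $g=\Pi r$, where $r$ is rational without poles on $\partial\omega$. Let $\zeta\in C_0^\infty(\omega)$, with
$0\le\zeta\le1$, equal $1$ near the poles of $r$ in $\omega$. Put
\[
I(f,g)=-2i\int_\omega fg\,\db\zeta\,dx .
\]
For holomorphic $f$, this is $2\pi i$ times the sum of the residues of $fg$ in $\omega$. We claim that
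\begin{equation}\label{dual}
|I(f_h,g)|\le C\sup_{\omega\cap\{\zeta<1\}}|r|,\qquad
\limsup_{h\to0}|I(f_h,g)|^2\le\int_{\partial\omega}\frac{|g|^2}{\kappa\,m_\alpha}\,ds,
\end{equation}
the first bound being valid for small $h$, uniformly in $r$ for fixed $\zeta$.

By density we may assume, in proving \eqref{dual}, that $v_h\in C_0^\infty(\Omega)$. For an admissible $\eta$, put
\[
\xi=(1-\eta)\min\Bigl\{1,\frac{2d}{r_h}\Bigr\}+\eta\min\Bigl\{1,\Bigl(1+\frac{\sigma}{R\sqrt h}\Bigr)_+\Bigr\},
\qquad\phi=\frac{(1-\zeta)\,g\,\xi}{G_h}.
\]
For small $h$, the function $\phi$ is locally Lipschitz in $\Omega$, and $\xi=1$ near $\supp\zeta$. From
$\int\db(v_h\phi)=0$ we get
\begin{equation}\label{parts}
\int f_hg\,\db\zeta=\int\phi\,\db v_h+\int_\omega f_hg\,\db\xi+\int_{\Omega\setminus\omega}v_hg\,\db(\xi/G_h).
\end{equation}

\emph{The first term.} Its squared modulus is at most $(4h)^{-1}\int|\phi|^2e^{2\psi/h}$. The part of $\omega$ outside
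the charts contributes $O(e^{-c/h})$. In the charts,
\[
\frac1h|\phi|^2e^{2\psi/h}\,dx\le\frac{|(1-\zeta)g|^2}{m_{\alpha(h)}}\,\frac{e^{U_h}}{a_h}\,e^{-\sigma^2/h}\,dT\,ds,
\]
and by \eqref{dom} the density on the right is at most $C(1+T)^{-2}\sup|r|^2$. By \eqref{lim}, \eqref{ext} and
\eqref{kappa}, the upper limit of $h^{-1}\int|\phi|^2e^{2\psi/h}$ is at most $\int|g|^2(\kappa m_\alpha)^{-1}ds$.

\emph{The second term.} In $\omega$, the gradient of $\xi$ is supported in $Y_h=\{0<d\le r_h/2\}$, and
$r_h|\nabla\xi|\le C(1-\eta)+\sqrt h\,|\nabla\eta|$. Also $|f_h|^2\le Cu^2e^{U_h}$, where $u=|v_h|e^{-\Psi/h}$. By the
Cauchy--Schwarz inequality and \eqref{hardy}, the squared modulus of this term is at most
\[
C\iint_{Y_h}\delta^{-N}|g|^2\,\frac{e^{U_h}}{a_h}\,\bigl(1-\eta+\sqrt h\,|\nabla\eta|\bigr)^2\,dT\,ds .
\]
For $x\in Y_h$, the nearest points of $\partial\omega$ lie on $\Gf$. Hence $w\lesssim d^2\le h$, and \eqref{dom} again
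provides the majorant $C(1+T)^{-2}\sup|r|^2$. For almost every $y\in\partial\omega\cap\partial\Omega$ and fixed $T$, we have
$d(x)/\dist(x,\partial\Omega)\to1$, so that $x\notin Y_h$ for small $h$. The upper limit is therefore at most a constant,
independent of $\eta$, times the length of $\Gf\setminus\{\eta=1\}$.

\emph{The third term.} It is an integral over the outer strip. There, by \eqref{ext}, the integrand is at most
$C_\eta\,u\,h^{-1/4}e^{-\sigma^2/2h}(R^{-1}+o(1))$. By \eqref{apriori}, the $L^2$ norm of $u$ on the strip is at most
$C_\eta$. So this term is at most $C_\eta(R^{-1}+o(1))$.

The choice $\eta=0$ gives the first bound in \eqref{dual}. For the second, let $h\to0$, then $R\to\infty$, and finally
let the length of $\Gf\setminus\{\eta=1\}$ tend to zero.

Now take $z'$ in the interior of $\{\zeta=1\}$. The Cauchy--Pompeiu formula gives
\[
(\Pi f_h)(z')=\frac1{2\pi i}\,I\Bigl(f_h,\frac{\Pi}{z-z'}\Bigr)-\frac1\pi\int\frac{\zeta\,\Pi\,\db f_h}{z-z'}\,dx .
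\]
The first term is holomorphic in $z'$, and locally uniformly bounded by \eqref{dual}. The second is $O(e^{-c/h})$ in
$L^2$, by \eqref{weight} and because $w\ge c$ on $\supp\zeta$. This proves the first assertion. By Montel's theorem, a
subsequence of $(f_h)$ converges to a holomorphic function $f$.

By \eqref{dual} and the Riesz representation theorem, there is a function $\varphi$ on $\partial\omega$ with
$\int\kappa m_\alpha|\varphi|^2ds\le1$ and $I(f,g)=\int_{\partial\omega}\varphi g\,dz$ for all $g$ as above. Taking
$g=\Pi/(z-z')$, we see that the Cauchy integral of $\Pi\varphi\in L^2(\partial\omega)$ equals $\Pi f$ in $\omega$ and
vanishes off $\overline\omega$. Hence $f\in\cH$, with boundary values $\varphi$.
\end{proof}

\subsection{End of the proofs}
The eigenvalues may have different orders of magnitude, so we compare their products.

\begin{proof}[Proof of Theorem~\ref{general}]
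Put $d\nu_h=m_{\alpha(h)}e^{2(w-S)/h-U_h}\mathbf 1_L\,dx$. By \eqref{weight} and \eqref{apriori},
\begin{equation}\label{norm}
0\le e^{-2S/h}\cN_h(v)-\int|v/G_h|^2\,d\nu_h\le Ch^{-1}e^{-S/h}\cE_h(v).
\end{equation}
Let $V_k(h)=\det\bigl(\int z^i\bar z^j\,d\nu_h\bigr)_{0\le i,j<k}$. The density of $\nu_h$ is $O(h^{-1/2})$, and it is
bounded below on a disc of radius $h$. Hence, for small $h$,
\begin{equation}\label{poly}
h^C\le V_k(h)\le h^{-C}.
\end{equation}

For $\mathbf f=(f_1,\dots,f_k)$ holomorphic near $L$, the function
\[
D_{\mathbf f}(z_1,\dots,z_k)=\frac{\det(f_i(z_j))}{\prod_{i<j}(z_j-z_i)}
\]
is a determinant of divided differences. By Cauchy's formula, it converges uniformly on $L^k$ whenever $\mathbf f$ converges
uniformly near $L$. Andr\'eief's identity gives
\begin{equation}\label{andreief}
\det\Bigl(\int f_i\bar f_j\,d\nu_h\Bigr)=V_k(h)\int_{L^k}|D_{\mathbf f}|^2\,d\pi_h,\qquad
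d\pi_h=\frac{\prod_{i<j}|z_j-z_i|^2}{k!\,V_k(h)}\,d\nu_h^{\otimes k},
\end{equation}
and $\pi_h$ is a probability measure. Pass to a subsequence along which $\pi_h$ converges weakly to some $\pi_0$. Let
$\Theta_k$ be the maximum of $\int|D_{\mathbf f}|^2d\pi_0$ over all $\mathbf f\in\cH^k$ whose Gram matrix is at most the
identity. It is positive, since $D_{\mathbf f}=1$ for $\mathbf f=(1,z,\dots,z^{k-1})$. We claim that
\begin{equation}\label{product}
\frac1{V_k(h)}\prod_{j=1}^k\frac{he^{-2S/h}}{\lambda_j(h)}\longrightarrow\Theta_k .
\end{equation}

The product in \eqref{product} is the maximum of $\det\bigl(e^{-2S/h}\cN_h(v_i,v_j)\bigr)$ over the $k$-tuples whose Gram matrix
for $\cE_h$ is at most the identity. Approximate a maximiser for $\Theta_k$ by an element of $\cR^k$, and apply
Proposition~\ref{p-up}, \eqref{norm} and \eqref{andreief}. This shows that the lower limit in \eqref{product} is at least $\Theta_k$.

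For the upper limit, take the first $k$ eigenfunctions, orthonormal for $\cE_h$. Apply Proposition~\ref{p-low} to them and
to their linear combinations. Along a subsequence we obtain holomorphic $k$-tuples $\mathbf f_h$ converging uniformly near $L$
to some $\mathbf f\in\cH^k$ with Gram matrix at most the identity. By \eqref{norm}, the product equals
$\det(\int f_{h,i}\bar f_{h,j}\,d\nu_h)+O(e^{-c/h})$. Now \eqref{poly} and \eqref{andreief} give \eqref{product}.

The substitution $v=G_hf$ shows that the numbers $he^{-2S/h}/\mu_j(h)$ are the eigenvalues of the form $\int|f|^2d\nu_h$ on
$(\cH,\|\cdot\|_{\alpha(h)})$. By \eqref{andreief} and the compactness of the unit ball, \eqref{product} also holds with
$\mu_j$ in place of $\lambda_j$. Thus $\prod_{j\le k}\lambda_j/\mu_j\to1$ for every $k$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
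Now $\pi_0$ is the point mass at $(z_0,\dots,z_0)$, where $D_{\mathbf f}=\det\bigl(f_i^{(j-1)}(z_0)/(j-1)!\bigr)$. So
$\Theta_k$ is the Gram determinant of the first $k$ Taylor coefficients at $z_0$, viewed as functionals on $\cH$. By
Gram--Schmidt orthogonalisation,
\[
\Theta_k=\prod_{j=1}^k\bigl(m_\alpha(z_0)\,C_j(\alpha)\bigr)^{-1}.
\]
Since $\nabla U_h=O(|\log h|)$ near $z_0$, Laplace's method gives
\[
V_k(h)\sim\prod_{j=1}^km_\alpha(z_0)\,e^{-U_h(z_0)}\,h^j\beta_j .
\]
Here $\beta_j$ is the squared norm of the monic orthogonal polynomial in $z$ of degree $j-1$ for the weight
$\exp\langle\Hess w(z_0)x,x\rangle$. This weight has mass $\pi/\sqrt H$. Let $\mathbb E$ be the corresponding Gaussian
expectation, so that $\mathbb E|z|^2=B(z_0)/(2H)$. The generating function
$e_\tau(z)=\exp(\tau z-\frac12\tau^2\,\mathbb Ez^2)$ satisfies $\mathbb E(e_\tau\overline{e_{\tau'}})=\exp(\tau\bar\tau'\,\mathbb E|z|^2)$. Therefore
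\[
\beta_j=\frac{\pi\,(j-1)!}{\sqrt H}\Bigl(\frac{B(z_0)}{2H}\Bigr)^{j-1}.
\]
Dividing \eqref{product} by the same relation for $k-1$ gives the formula for $\lambda_k(h)$.

Next, $U_h(z_0)=\frac\theta2\log h+\int_{\Gamma_+}\log(a+\sqrt h)\,d\hm_{z_0}$. The integral is $o(|\log h|)$ by dominated
convergence, and it tends to $A$ by monotone convergence. In the simply connected case, let $\Phi$ map the unit disc
conformally onto the component, with $\Phi(0)=z_0$ and $\Phi'(0)=\varrho$. The function $\Phi'$ is outer, so Szeg\H o's theorem
for the weight $(\kappa\circ\Phi)|\Phi'|$ gives $C_k=2\pi\varrho^{2k-1}\exp\int\log\kappa\,d\hm_{z_0}$.
\end{proof}

\section{Proof of Theorem~\ref{generic}}

In this section $\partial\Omega$ and $B$ are smooth.

\subsection{A criterion for regularity}\label{s-crit}
Assume that $0$ is a regular value of $B$ and of $B|_{\partial\Omega}$, and take $Z=\{B=0\}\cap\partial\Omega$. Hopf's lemma
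in $\{B>0\}$ shows that $B<0$ at each point of $\partial\omega\setminus Z$ where $\nabla w=0$.

We use Caffarelli's dichotomy \cite{Ca2,FGS}. At a point $p\in\Gf$, the functions $r^{-2}w(p+rx)$ converge in $C^1_{\mathrm{loc}}$
either to $\frac12|B(p)|(x\cdot e)_+^2$ for a unit vector $e$, or to a quadratic form $q\ge0$ with $\Delta q=|B(p)|$. In the second case $p$ is called
\emph{singular}, and $\{w=0\}$ has density zero at $p$. We also call a point $p\in Z$ singular if $\nabla w(p)=0$ and $\omega$
contains a small circular sector with vertex $p$ and aperture larger than $\pi/2$.

\begin{proposition}\label{p-crit}
If there are no singular points, then $B$ is regular.
\end{proposition}

Away from $Z$ the argument is classical \cite{Ca2,Ur,We}. We give it in a form that also covers $Z$.

\begin{proof}
We show that, near each $p\in\partial\omega$, the set $\omega$ is Lipschitz and $w\ge c\,\delta d^2$. This is clear if
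$\nabla w(p)\ne0$. Otherwise we work with \eqref{local}. The maximum principle for $w-b_0|x-y|^2/4$ gives
\begin{equation}\label{nondeg}
\sup_{D(y,r)}w\ge b_0r^2/4\qquad\text{if }y\in\overline\omega\text{ and }b\ge b_0>0\text{ in }D(y,r).
\end{equation}

\emph{Step 1: flat solutions.} Fix $\eps\in(0,\frac12)$. Suppose that, in the unit disc or half-disc, $b$ and $w$ are
sufficiently $C^1$-close to $1$ and to $\frac12(x_2)_+^2$. Let $e$ be a unit vector with $e_2\ge\eps$, and let $x^*\in\omega$
with $|x^*|<\frac12$. The function
\[
\eps^{-1}\partial_ew-w+\tfrac18|x-x^*|^2
\]
is superharmonic in $\omega\cap D(0,1)$ and non-negative on its boundary. Hence $\partial_ew(x^*)\ge0$. It follows that, in
$D(0,\frac14)$, the set $\omega$ is an epigraph with Lipschitz constant $O(\eps)$. For $y$ on the graph,
$w(y_1,y_2+t)\ge\sup_{D(y,t/4)}w$, so \eqref{nondeg} gives $w\ge cd^2$. This settles the non-singular points of $\Gf$.

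\emph{Step 2: blow-ups on $\partial\Omega$.} Let $p=0\in\partial\Omega$ and $\nabla w(0)=0$. Put $j=3$ if $p\in Z$, and $j=2$
otherwise. Let $b_*$ be the leading homogeneous part of $b$, which has degree $j-2$. By \eqref{growth} and elliptic estimates,
the functions $w_r(x)=r^{-j}w(rx)$ are precompact in $C^1_{\mathrm{loc}}$ of the closed half-plane. The Weiss energy
\[
W(r)=\int_{|x|<1,\,x_2>0}\bigl(|\nabla w_r|^2+2b_*w_r\bigr)-j\int_{|x|=1,\,x_2>0}w_r^2
\]
is bounded, and an integration by parts gives
\[
W'(r)=\frac2r\int_{|x|=1,\,x_2>0}(x\cdot\nabla w_r-jw_r)^2+O(1).
\]
So each limit $w_*$ as $r\to0$ is homogeneous of degree $j$. It is non-zero, by \eqref{nondeg} if $j=2$ and by
$\Delta w_*\le b_*$ if $j=3$. On each sector of $\{w_*>0\}$ it solves $\Delta w_*=b_*$, and is thus a homogeneous polynomial. This
polynomial has a double zero on any bounding ray that lies in the open half-plane.

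If $j=2$, the degree is too low for such a ray to exist. Then $w_*=\frac12b(0)x_2^2$, and Step~1 applies.

\emph{Step 3: the case $j=3$.} After a reflection, $b_*<0$ on the positive $x_1$-axis. Suppose that a sector has a bounding ray of
argument $\vartheta\in(0,\pi)$. Counting zeros, we see that its other ray lies on the $x_1$-axis, and that $w_*=cx_2\ell^2$ on the sector, where
$c>0$ and $\ell=x_1\sin\vartheta-x_2\cos\vartheta$. Hence
\[
b_*=2c\bigl((2+\cos2\vartheta)\,x_2-x_1\sin2\vartheta\bigr).
\]
This forces $\vartheta<\pi/2$ and leaves at most two pairs $(c,\vartheta)$. Fix $\vartheta_0\in(0,\pi/2)$ above these values of $\vartheta$. On the
sector $\vartheta_0<\arg x<\pi$, a limit $w_*$ either is positive and solves $\Delta w_*=b_*$, or vanishes identically. In the second case,
$w_*$ is one of the at most two functions $cx_2\ell_+^2$.

If all limits were of the first kind, then $p$ would be singular. The set of limits is compact and connected, and those of the
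first kind form a closed subset. Therefore $w_r\to cx_2\ell_+^2$ as $r\to0$.

Take $\eps$ small compared with $\vartheta$. For a small fixed $\rho$ and all small $r$, Step~1 applies, after rotation and
scaling, in $D(re^{i\vartheta},\rho r)$. Thus, in a thin cone around the ray, $\partial\omega$ is a graph of slope $O(\eps)$ and
$w\ge c|x|d^2$. For larger arguments we have $b\ge c|x|$ and $w=o(|x|^3)$, so $w=0$ by \eqref{nondeg}. For smaller arguments,
$C^1$ convergence gives $w\ge c|x|^2x_2$. Hence $\omega$ is a Lipschitz wedge at $p$, and $w\ge c\,\delta d^2$ in it.
\end{proof}

\subsection{Proof of Theorem~\ref{generic}}
The treatment of the interior singular points follows the scheme of Monneau \cite{Mo}; see also \cite{FRS}.

Let $w_t$ and $\omega_t$ correspond to $B+t$. By the comparison principle they increase with $t$. By Sard's theorem, we may
restrict $t$ to the open set of full measure on which Section~\ref{s-crit} applies. For $t'>t$, we have
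$-\Delta(w_{t'}-w_t)=t'-t$ in $\omega_t$. Let $O\subset\omega_t$ be open, and let $\phi\in C(\overline O)$ vanish on $\partial O$ and have a
bounded Laplacian in $O$. The maximum principle gives
\begin{equation}\label{comp}
w_{t'}-w_t\ge c_\phi\,(t'-t)\,|\phi|\quad\text{in }O .
\end{equation}

\emph{Interior singular points.} Let $p\in\Omega$ be singular for $t$, with blow-up $q$. Since $w_t$ is locally $C^{1,1}$, we may use
\eqref{comp} with $O=\omega_t$ and $\phi=\zeta\,\partial_jw_t$, where $\zeta$ is a cut-off function around $p$. Thus
$w_{t'}\ge w_t+c(t'-t)|\nabla w_t|$ near $p$. Suppose that $w_{t'}(p')=0$, with $t'>t$ and $|p'-p|\le r$. On $D(p',r)$ we have
$\Delta(w_{t'}-q(\cdot-p))\le Cr$. The mean value inequality gives
\[
0\ge\frac1{\pi r^2}\int_{D(p',r)}\bigl(w_{t'}-q(\cdot-p)\bigr)-Cr^3\ge c\,(t'-t)\,r-o(r^2).
\]
So $t'-t=o(r)$ as $r\to0$, at a rate depending on $(p,t)$. In particular, each point is singular for at most one parameter,
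which we call $\tau(p)$. Let $\Sigma$ be the set of all such points.

For $p\in\Sigma$, the zero set of $q$ lies in a line. So there are an integer $l$ and a line of rational slope such that, whenever
$w_{\tau(p)}(p')=0$ and $|p'-p|<1/l$, the vector $p'-p$ makes an angle at most $\pi/4$ with that line. Of any two points of $\Sigma$,
the one with the larger parameter is a zero of the solution for the smaller parameter. Sorting the points by $l$ and by the line, we
conclude that $\Sigma$ is covered by countably many Lipschitz arcs $\gamma$.

Fix $\eps>0$. Let $\Sigma_l$ be the set of $p\in\Sigma$ such that $\tau(p')-\tau(p)\le\eps|p'-p|$ for all $p'\in\Sigma\cap D(p,1/l)$.
These sets increase to $\Sigma$, and on $\Sigma_l$ the function $\tau$ is $\eps$-Lipschitz at distances below $1/l$. Hence $\tau(\Sigma\cap\gamma)$ has outer measure
at most $\eps$ times the length of $\gamma$. So $\tau(\Sigma)$ is a null set.

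\emph{Singular points on $\partial\Omega$.} The zeros of $B+t$ on $\partial\Omega$ form countably many smooth branches $p(t)$. Suppose that
$p(t)$ is singular for $t$. Use \eqref{comp} in a sector of aperture larger than $\pi/2$, with $\phi$ a cut-off of its positive homogeneous harmonic
function. At the point of the bisector at distance $t'-t$ from $p(t)$, we get $w_{t'}\ge c(t'-t)^{3-\eps}$ for some $\eps>0$. If
$\nabla w_{t'}(p(t'))=0$, then \eqref{growth} gives $w_{t'}\le C(t'-t)^3$ at the same point. So $p(t')$ is not singular for $t'$ slightly larger
than $t$, and each branch has only countably many singular parameters. By Proposition~\ref{p-crit}, $B+t$ is regular for almost every $t$.

\emph{The Szeg\H o condition.} Put $a_t=|\nabla w_t|$ on $\partial\Omega$. This function increases with $t$, so for each bounded interval $J$,
\[
\int_J\int_{\{a_t>0\}}|\log a_t|\;\partial_ta_t\,ds\,dt\le|\partial\Omega|\int_0^C|\log a|\,da<\infty .
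\]
The inner integral is thus finite for almost every $t$. If $\omega_t$ is Lipschitz, then $d\hm_{z_0}/ds$ is the normal derivative of its Green
function. Apply \eqref{comp} to the Green function, cut off near the pole. This gives $d\hm_{z_0}\le C\,\partial_ta_t\,ds$ on $\{a_t>0\}$, and
\eqref{Sz} follows.

\emph{Density.} Start from a regular field satisfying \eqref{Sz}. Let $0\le\phi\in C_0^\infty(\omega)$ have a unique, non-degenerate maximum at a
maximum point of $w$. For $\eps>0$, the function $w+\eps\phi$ solves the obstacle problem for $B-\eps\Delta\phi$. It has a unique, non-degenerate
maximum and agrees with $w$ near $\partial\omega$. \qed

\begin{remark}\label{rate}
Under Assumption~\ref{ass} alone, \eqref{apriori} remains valid and gives $\lambda_1(h)\ge ch^2e^{-2S/h}$. Conversely, take a smooth domain
$\Omega'\Subset\Omega$ outside which $w\le\eps$. Theorem~\ref{generic} provides a smooth $\psi'$ with $|\psi'-\psi|\le\eps$ on $\Omega'$ such that $\Delta\psi'$
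is regular in $\Omega'$. The maximum principle in $\Omega'\cap\omega$ gives $\Psi'\ge\Psi-2\eps$, and hence $S'\ge S-3\eps$. Moreover
$\lambda_k\le e^{4\eps/h}\lambda_k'$ by \eqref{forms}, and $h\log\lambda_k'\to-2S'$ by \eqref{poly} and \eqref{product}. Therefore
$h\log\lambda_k(h)\to-2S$, which contains \eqref{HKS}.
\end{remark}

\section{Two examples in the unit disc}\label{s-ex}

\subsection{A radial magnetic field}
Let $B=\beta^2-|x|^2$ with $0<\beta<1/\sqrt2$, as in \cite[Section~5]{HKS}. Then $w=\frac1{16}(2\beta^2-|x|^2)_+^2$ and $\theta=1$.
Corollary~\ref{cor} gives
\[
\lambda_k(h)\sim\sqrt{\frac2\pi}\;\frac{\beta^{4k}}{(k-1)!}\;h^{3/2-k}\,e^{-\beta^4/(2h)} .
\]

\subsection{A magnetic field vanishing on a chord}

\begin{proposition}
Let $B=\beta-x_1$ with $|\beta|<\frac12$. Then all the hypotheses of Corollary~\ref{cor} hold, and $0<\theta<1$.
\end{proposition}

\begin{proof}
\emph{Regularity.} For $q$ on the chord $\{x_1=\beta\}$, the function $u_q=(x-q)\cdot\nabla w-3w$ is harmonic in $\omega$. It vanishes on $\Gf$ and equals
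$-a\,(1-q\cdot x)\le0$ on the circle. So $u_q\le0$, and $w/|x-q|^3$ is non-increasing along rays from $q$. Thus $\omega$ is star-shaped about every point of
the open chord, and $\{w=0\}$ has positive density at each point of $\Gf$.

At the ends of the chord, $\{B>0\}$ has aperture $\arccos(-\beta)>\pi/3$. Since $w$ is positive and superharmonic in this set, it cannot vanish to third
order there. By \eqref{growth}, $\nabla w\ne0$ at these two points. Proposition~\ref{p-crit} now shows that $B$ is regular.

\emph{The exponent and the Szeg\H o condition.} The potential $\psi_0=\frac18(x_1-2\beta)(1-|x|^2)$ takes positive values. So $w\ne-\psi_0$, and $\Gf$ is
non-empty. Since $\Gamma_+$ is also non-empty, $0<\theta<1$. Write $\partial_z\psi_0=Q(z,\bar z)$ with $Q$ a quadratic polynomial. The function
$z^2\bigl(\partial_z\Psi-Q(z,1/z)\bigr)$ is bounded and holomorphic in $\omega$, and has modulus $a/2$ on $\Gamma_+$. This implies \eqref{Sz}.

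\emph{The maximum.} Let $\omega^+=\omega\cap\{x_2>0\}$, and let $X$ be the conformal vector field $iz-\frac{i\beta}2(1+z^2)$. It is vertical on the $x_1$-axis
and equals $(1-\beta\cos\varphi)\partial_\varphi$ on the circle. As $w$ is even in $x_2$, the derivative $Xw$ vanishes on $\partial\omega^+$. In $\omega^+$,
\[
\Delta(Xw)=\Div\bigl((x_1-\beta)X\bigr)=-x_2\,(1+2\beta^2-3\beta x_1)<0 .
\]
So $w$ is non-decreasing along the flow of $X$ in the upper half-disc. Taking normal derivatives, we find that $(1-\beta\cos\varphi)\,|\nabla w(e^{i\varphi})|$ is
non-decreasing on $[0,\pi]$. Hence $u=u_{(\beta,0)}$ is non-increasing and non-constant along the upper half of $\partial\omega$, traversed from right to left.
Map $\omega$ conformally and symmetrically onto the disc, sending a given point of the axis to $0$ with positive derivative. The first cosine coefficient of the transplanted $u$ is then
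positive. So $\partial_1u>0$ on the axis.

The function $\partial_2w$ is harmonic in $\omega^+$, and its boundary values are non-positive and not all zero. So all critical points of $w$ in $\omega$ lie on the axis, and
$\partial_2^2w<0$ there by Hopf's lemma. At a critical point, $\partial_1\partial_2w=0$ and $(x_1-\beta)\partial_1^2w=\partial_1u>0$. Hence the maxima lie in $\{x_1<\beta\}$, where every
critical point of $w(\cdot,0)$ is a non-degenerate maximum. There is therefore exactly one maximum, and it is non-degenerate.
\end{proof}

\section{Proof of Theorem~\ref{counter}}

Put $\gamma=1/(2m+6)$. Let $K_0$ be a Cantor set of ratio $\frac14$ on the unit circle, and let $g_0$ be the Green function of its complement with pole at infinity.
For a large integer $l$, put $K=\{z:(2z)^l\in K_0\}$, a subset of the circle $|z|=\frac12$. The function $g_0((2z)^l)/l$ is positive and harmonic off $K$. It is at least
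$\log2$ on $\partial\Omega$ and equals $g_0(0)/l$ at the origin. We can thus fix $l$ so that $K$ has harmonic measure larger than $1-\gamma$ in $\Omega\setminus K$ at the origin.

Choose a smooth radial function $w_0\ge0$ with a unique, non-degenerate maximum $S$ at the origin. We require that $w_0=(|x|-\frac12)^2$ near $|x|=\frac12$, that $w_0=1-|x|$ near $\partial\Omega$,
and that $w_0$ has no other zeros. By Sard's theorem we may also assume that $0$ is a regular value of $\Delta w_0$.

Consider the smooth functions $\phi\ge0$ that are supported in a fixed thin annulus around $|x|=\frac12$, vanish near $K$, and satisfy $\|\phi\|_{C^{m+2}}<\eps_0$. Let $\mathcal X$ be
their closure in $C^{m+2}$. For $\phi\in\mathcal X$, put $w=w_0+\phi$ and $B=-\Delta w$. Then $w=-\psi_0$ solves the obstacle problem. If $\eps_0$ is small, neither its maximum nor
the zero set of $B$ depends on $\phi$. We exhibit two dense subsets of $\mathcal X$.

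\emph{First family.} Suppose that $\phi$ vanishes near $K$. Then it vanishes near a finite union $K'\supset K$ of disjoint closed arcs. Let $\Theta$ be the harmonic measure of $K'$ in
$\Omega\setminus K'$, so that $\Theta(0)>1-\gamma$. There is a holomorphic function $f$ in $\Omega\setminus K'$ with $\log|f|^2=\frac12|\log h|\,\Theta+O(1)$, because the periods can be made integral by adding a
bounded combination of the harmonic measures of the arcs. Cut $f$ off in a layer of width $\sqrt h$ around $K'$ and in a layer of width $h$ along $\partial\Omega$. In both layers
$w=O(h)$. The resulting function has $\cE_h=O(1)$ and $\cN_h\ge ch^{1-\Theta(0)/2}e^{2S/h}$. Hence
\begin{equation}\label{fam1}
\lambda_1(h)\le Ch^{\Theta(0)/2}e^{-2S/h}.
\end{equation}

\emph{Second family.} Suppose that $\phi\ge c\dist(\cdot,K)^{m+3}$ near $|x|=\frac12$. Such functions are dense: add a small multiple of a cut-off of the $(m+3)$th power of a regularised
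distance to $K$. The $\rho$-neighbourhood of $K$ in the circle has length $O(\rho^{1/2})$. It follows that $\int_\Omega e^{-2w/h}\le Ch^{1/2+\gamma}$, and so
\[
\|\db v\|_{L^1}^2\le Ch^{\gamma-1/2}\cE_h(v),\qquad v\in H_0^1(\Omega).
\]
Write $v$ as the Cauchy transform of $\db v$. The part that comes from $\{|x|>\frac14\}$ is bounded by $C\|\db v\|_{L^1}$ on $\{|x|<\frac18\}$. The other part has squared $L^2$ norm
$O(e^{-c/h})\cE_h(v)$. On $\{|x|\ge\frac18\}$ we use $w\le S-c$ and $h\|v\|^2_{L^2}\le C\cE_h(v)$. Altogether $\cN_h\le Ch^{\gamma+1/2}e^{2S/h}\cE_h$, that is,
\begin{equation}\label{fam2}
\lambda_1(h)\ge ch^{1/2-\gamma}e^{-2S/h}.
\end{equation}

For fixed $h$, the quotient $\log(\lambda_1e^{2S/h})/\log h$ is continuous in $\phi$. Let $j\ge2$. By \eqref{fam1}, the $\phi$ for which it exceeds $\frac12-\frac\gamma2$ for some $h<1/j$ form an
open dense subset of $\mathcal X$. By \eqref{fam2}, so do those for which it is below $\frac12-\frac{3\gamma}4$ for some $h<1/j$. Baire's theorem gives a $\phi$ in all these sets. \qed

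\section{Conclusion}
For regular fields, the logarithmic bounds \eqref{HKS} can be replaced by an asymptotic equivalent of every eigenvalue, whatever the topology of $\Omega$ and the circulations
of $\Ab$. The ground state energy of the full Pauli operator is the smaller of the two values of $\lambda_1(h)$ obtained for $\Ab$ and for $-\Ab$.

Theorem~\ref{counter} shows that some hypothesis on the free boundary is needed in every class of finite smoothness. We have not determined the prefactor for the exceptional $C^\infty$
or real-analytic fields whose free boundary has singular points. Our compactness argument also gives no rate for the relative error.

\end{document}
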